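# The best constant in the uncentered Hardy–Littlewood maximal inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the weak type (1,1) inequality for the uncentered Hardy–Littlewood maximal operator on $\mathbb R^n$, over balls or over axis-parallel cubes, is $2^n$ in every dimension. More generally, we find the best constant for every translation- and dilation-invariant family of convex sets. For the homothets of a convex body $K$ it is $|K-K|/|K|$. The proof rests on a sharp fractional Vitali lemma, proved one ray at a time. For Euclidean balls, the same method gives the exact exponential growth rate of the $L^p$ norm as $n\to\infty$.

## 1. Introduction

The uncentered maximal operator on $\mathbb R^n$ is

$$M_nf(x)=\sup_{B\ni x}\frac1{|B|}\int_B|f|,$$

where $B$ runs over open Euclidean balls. Let $w_n$ be the least constant such that

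$$s\,|\{M_nf>s\}|\le w_n\|f\|_1\qquad(f\in L^1,\ s>0).$$

We write $\|M_n\|_p$ for the operator norm on $L^p$, and $p'=p/(p-1)$.

### 1.1. Previous results

**The weak type constant.** On the line it is classical that $w_1=2$; see [3]. In general, an approximate point mass gives $w_n\ge2^n$, and the Vitali–Wiener covering argument [19] gives $w_n\le3^n$.

In high dimensions one does better by comparison with the centered operator, $M_nf\le2^nM_n^cf$. Stein and Strömberg [18] bounded the centered constant by $O(n)$ for balls and by $O(n\log n)$ for symmetric convex bodies. Spector and Stockdale [17] recently improved the bound for balls, which gives $w_n=O(2^n\sqrt n\log n)$. See [20] for further work on the centered constants.

This comparison cannot give $2^n$, because the centered constants exceed 1. For cubes they tend to infinity (Aldaz [2]). For balls with $n\ge2$, a weak type constant of 1 would imply $\|M_n^c\|_p\le p'$, which is false by [4].

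For the centered operator on the line, the best weak type constant is due to Melas [13] and the $L^p$ norm to Madrid [12]; see also [4]. To my knowledge, the best uncentered weak type constant was not known in any dimension $n\ge2$, for balls or for cubes.

**The $L^p$ norm.** Grafakos and Montgomery-Smith [7] computed $\|M_1\|_p$. They also proved that $\|M_n\|_p\ge c_p\gamma_p^{\,n}$, where

$$\gamma_p=2\left(\frac{a^a}{(1+a)^{1+a}}\right)^{1/2},\qquad a=\frac1{p'}.\tag{1}$$

Interpolation gives $\|M_n\|_p\le p'w_n^{1/p}$, which has the larger exponential rate $2^{1/p}$. For $p=2$ the two rates are $(64/27)^{1/4}=1.2408\ldots$ and $\sqrt2$.

**Tauberian constants.** For $0<\alpha<1$ let

$$C_n(\alpha)=\sup_{0<|A|<\infty}\frac{|\{M_n\mathbf 1_A>\alpha\}|}{|A|}.$$

For fixed $n$, Mukherjee [14] found the order of $C_n(\alpha)-1$ as $\alpha\to1$, confirming a conjecture of Hagelstein and Parissis [10]. We treat the complementary regime, with $\alpha$ fixed and $n\to\infty$.

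### 1.2. New results

A *convex basis* is a nonempty family $\mathcal B$ of nonempty bounded open convex subsets of $\mathbb R^n$ that is invariant under translations and positive dilations. Define

$$M_{\mathcal B}f(x)=\sup_{x\in B\in\mathcal B}\frac1{|B|}\int_B|f|,$$

$$D=\bigcup\{B\in\mathcal B:\ 0\in B,\ |B|=1\},\qquad \kappa=|D|\in[1,\infty].$$

**Theorem 1.** *For every convex basis $\mathcal B$ and every nonzero $f\in L^1(\mathbb R^n)$,*

$$\sup_{s>0}\ s\,|\{M_{\mathcal B}f>s\}|=\kappa\,\|f\|_1 .$$

*Thus the best weak type (1,1) constant of $M_{\mathcal B}$ is $\kappa$. In particular, $w_n=2^n$ for every $n$.*

The new part is the upper bound. The lower bound is the usual point-mass test; compare [11]. For bases of symmetric sets, the qualitative criterion $\kappa<\infty$ for weak type goes back to Moriyón's appendix to [9].

By translation invariance, $D$ is the union of the sets $B-B$ over all $B\in\mathcal B$ with $|B|=1$. This gives the following values.

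| Basis | Best constant |
|---|---|
| Balls of any fixed norm, including axis-parallel cubes | $2^n$ |
| Homothets of a convex body $K$ | $\operatorname{vol}(K-K)/\operatorname{vol}(K)$ |
| Homothets of a simplex (see [15] for the volume) | $\binom{2n}{n}$ |
| Squares of all orientations in the plane | $2\pi$ |

The upper bound comes from a covering theorem.

**Theorem 2 (fractional Vitali lemma).** *For any $B_1,\dots,B_N\in\mathcal B$ there are weights $\lambda_j\in[0,1]$ such that*

$$\sum_j\lambda_j|B_j|=\Big|\bigcup_jB_j\Big|\qquad\text{and}\qquad\sum_j\lambda_j\mathbf 1_{B_j}\le\kappa\quad\text{everywhere}.$$

T. Radó conjectured that every finite family of axis-parallel squares has a disjoint subfamily covering a quarter of its union. Ajtai [1] disproved this. Dividing the weights by $2^n$ shows that the fractional version of the conjecture is true, in every dimension and for every norm.

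Let $f^*$ denote the decreasing rearrangement of $|f|$ on $(0,\infty)$.

**Theorem 3.** *If $\kappa<\infty$, then for every locally integrable $f$ and every $t>0$,*

$$(M_{\mathcal B}f)^*(t)\le\frac\kappa t\int_0^{t/\kappa}f^*(u)\,du .$$

*Moreover, $\|M_{\mathcal B}\|_p\le\kappa^{1/p}p'$ for $1<p<\infty$, and $\lim_{p\downarrow1}(p-1)\|M_{\mathcal B}\|_p=\kappa$.*

For Euclidean balls, a refinement shows that the Grafakos–Montgomery-Smith rate is the true one.

**Theorem 4.** *(a) For $1<p<\infty$ there are constants $0<c_p\le c_p'<\infty$ such that, for all $n$,*

$$c_p\,\gamma_p^{\,n}\le\|M_n\|_p\le c_p'\,n^{1/(2p)}\,\gamma_p^{\,n}.$$

*Hence $\lim_{n\to\infty}\|M_n\|_p^{1/n}=\gamma_p$.*

*(b) Let $\Phi$ be the standard normal distribution function. For fixed $0<\alpha<1$,*

$$\log C_n(\alpha)=\frac n2\log2-\frac{\sqrt n}{2}\,\Phi^{-1}(\alpha)+o(\sqrt n).$$

The method also works in constant curvature. Let $V(r)$ be the volume of a geodesic ball of radius $r$.

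**Theorem 5.** *Let $n\ge2$. On the round sphere $\mathbb S^n$, the best weak type (1,1) constant of the uncentered maximal operator over geodesic balls is $2^n$. On hyperbolic space $\mathbb H^n$, with radii restricted to $(0,R]$, it is $V(2R)/V(R)$.*

We do not determine the exact value of $\|M_n\|_p$ for $n\ge2$, nor whether the factor $n^{1/(2p)}$ in Theorem 4 can be removed.

### 1.3. The method

In bounding the overlap of a cover we follow the work of Cichomski and Osękowski [5], which builds on [7, 8], and our ray lemma resembles one of their steps. They study the uncentered maximal operator on a star made of $k$ rays. On each ray they single out the ball through the hub that reaches farthest along that ray. This leads to a subcover whose overlap is at most the number of rays. Summing over the subcover gives a sharp weak type estimate.

Seen from any one of its points, $\mathbb R^n$ is a star with a continuum of rays. A convex set through that point meets each ray in an initial segment, so the set that reaches farthest again controls the ray.

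The difference is that every point is now a hub, and one selection must serve all hubs at once. In place of a subcover we use weights. They come from the Córdoba–Fefferman linearization [6], with the sets ordered by decreasing volume. We then pass to $L^p$ through a rearrangement inequality, as in [5, Theorem 1.3].

For Euclidean balls, the number $2^n$ also appears as a concentration threshold in Sakai's work on Hele-Shaw flows [16]. We use no potential theory here.

## 2. The ray lemma and the proof of Theorem 2

Let $B_1,\dots,B_N$ be nonempty bounded open convex sets, numbered so that

$$|B_1|\ge|B_2|\ge\dots\ge|B_N|.$$

Put

$$U=\bigcup_jB_j,\qquad E_j=B_j\setminus\bigcup_{i<j}B_i,\qquad\lambda_j=\frac{|E_j|}{|B_j|},\qquad T=\sum_j\lambda_j\mathbf 1_{B_j}.$$

We call $T$ the *overlap function* of the family. The sets $E_j$ partition $U$, so

$$\int T=\sum_j\lambda_j|B_j|=|U|.\tag{2}$$

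For $x\in E_j$ write $B_x=B_j$. Thus $B_x$ is a member of largest volume containing $x$:

$$x\in B_i\quad\Longrightarrow\quad|B_x|\ge|B_i|.\tag{3}$$

In this notation,

$$T(z)=\int_{\{x\in U:\ z\in B_x\}}\frac{dx}{|B_x|}.\tag{4}$$

**Lemma 6 (ray lemma).** *Let $L\subset\mathbb R^n$ be open and star-shaped about $0$. For $z\in\mathbb R^n$ let*

$$G=\{x\in U:\ z\in B_x\ \text{ and }\ x-z\in|B_x|^{1/n}L\}.$$

*Then $\displaystyle\int_G\frac{dx}{|B_x|}\le|L|$.*

*Proof.* Fix a unit vector $\theta$, and put

$$\ell(\theta)=\sup\{t>0:t\theta\in L\},\qquad I_\theta=\{t>0:z+t\theta\in G\}.$$

The set $I_\theta$ is bounded and Borel. We claim that

$$\int_{I_\theta}\frac{u^{n-1}\,du}{|B_{z+u\theta}|}\le\frac{\ell(\theta)^n}{n}.\tag{5}$$

We may assume that $I_\theta$ is nonempty. Take $t\in I_\theta$ and let $B=B_{z+t\theta}$. By the definition of $G$, the set $B$ contains both $z$ and $z+t\theta$, and $t\le|B|^{1/n}\ell(\theta)$.

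By convexity, $z+u\theta\in B$ for $0<u\le t$. Hence (3) gives $|B_{z+u\theta}|\ge|B|$ for these $u$. Therefore

$$\int_{I_\theta\cap(0,t]}\frac{u^{n-1}\,du}{|B_{z+u\theta}|}\le\frac1{|B|}\int_0^tu^{n-1}\,du=\frac{t^n}{n|B|}\le\frac{\ell(\theta)^n}n .$$

Letting $t\to\sup I_\theta$ within $I_\theta$ proves (5).

Now integrate (5) over $\theta$ with respect to surface measure. In polar coordinates, the left side becomes $\int_G|B_x|^{-1}dx$ and the right side becomes $|L|$. ∎

*Proof of Theorem 2.* Use the weights above. The first assertion is (2).

The set $D$ is a union of open convex sets containing $0$, so it is open and star-shaped about $0$. Suppose $z\in B_x$. Then $|B_x|^{-1/n}(B_x-z)$ belongs to $\mathcal B$, contains $0$, and has volume 1. It is therefore contained in $D$, and so $x-z\in|B_x|^{1/n}D$.

Thus, for $L=D$, the set $G$ in Lemma 6 is the whole domain of integration in (4). Hence $T(z)\le|D|=\kappa$. ∎

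## 3. Proof of Theorem 1

**Upper bound.** Given $f$ and $s>0$, call a finite family in $\mathcal B$ *admissible* if $|f|$ has average greater than $s$ on each member.

The set $\{M_{\mathcal B}f>s\}$ is the union of all members of $\mathcal B$ on which the average exceeds $s$. These members are open, so every compact subset of the level set is covered by an admissible family. Consequently,

$$|\{M_{\mathcal B}f>s\}|=\sup\{|U|:\ U\text{ is the union of an admissible family}\}.\tag{6}$$

For an admissible family, (2) gives

$$s|U|=\sum_j\lambda_j\,s|B_j|\le\sum_j\lambda_j\int_{B_j}|f|=\int|f|\,T.\tag{7}$$

Since $T\le\kappa$, it follows from (6) and (7) that $s|\{M_{\mathcal B}f>s\}|\le\kappa\|f\|_1$.

**Lower bound.** Normalize $\|f\|_1=1$ and put $f_\varepsilon=\varepsilon^{-n}f(\cdot/\varepsilon)$. If $x\in D$, some $B\in\mathcal B$ of volume 1 contains both $0$ and $x$. Since $B$ is open,

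$$\liminf_{\varepsilon\to0}M_{\mathcal B}f_\varepsilon(x)\ge\lim_{\varepsilon\to0}\int_B|f_\varepsilon|=1.$$

For $0<\eta<1$, Fatou's lemma therefore gives

$$\liminf_{\varepsilon\to0}|\{M_{\mathcal B}f_\varepsilon>\eta\}|\ge\kappa.$$

With $s=\eta\varepsilon^n$, dilation invariance gives

$$s|\{M_{\mathcal B}f>s\}|=\eta\,|\{M_{\mathcal B}f_\varepsilon>\eta\}|.$$

Letting $\varepsilon\to0$ and then $\eta\to1$, we obtain

$$\liminf_{s\to0}\ s\,|\{M_{\mathcal B}f>s\}|\ge\kappa\|f\|_1.\tag{8}$$

This completes the proof. ∎

## 4. Rearrangements and the proof of Theorem 3

The next lemma turns information about the distribution of $T$ into a bound for the maximal function.

**Lemma 7.** *Let $h:(0,1)\to[0,\infty)$ be nonincreasing, with $\int_0^1h=1$. Suppose that the overlap function of every finite family in $\mathcal B$ satisfies*

$$\int(T-\tau)_+\le|U|\int_0^1(h(v)-\tau)_+\,dv\qquad\text{for all }\tau>0.\tag{9}$$

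*Then*

$$(M_{\mathcal B}f)^*(t)\le\int_0^1f^*(tv)h(v)\,dv\qquad\text{and}\qquad\|M_{\mathcal B}\|_p\le\int_0^1v^{-1/p}h(v)\,dv.$$

*Proof.* By (2), inequality (9) also holds for $\tau=0$. Extend $h$ by zero to $[1,\infty)$. We first show that, for every measurable set $A$,

$$\int_AT\le|U|\int_0^{|A|/|U|}h(v)\,dv.\tag{10}$$

This is clear if $|A|$ is $0$ or $\infty$. Otherwise put $v_0=|A|/|U|$ and $\tau=h(v_0)$. Since $h$ is nonincreasing,

$$\int_AT\le\tau|A|+\int(T-\tau)_+\le|U|\Big(\tau v_0+\int_0^{v_0}(h-\tau)\Big)=|U|\int_0^{v_0}h.$$

Apply (10) to $A=\{|f|>y\}$ and integrate over $y>0$. Since $f^*(u)>y$ exactly when $u<|\{|f|>y\}|$, we get

$$\int|f|\,T\le|U|\int_0^1f^*(|U|v)\,h(v)\,dv.\tag{11}$$

Now let $0<s<(M_{\mathcal B}f)^*(t)$. Then $|\{M_{\mathcal B}f>s\}|>t$, so by (6) there is an admissible family with $|U|>t$. By (7), (11) and the monotonicity of $f^*$,

$$s\le\int_0^1f^*(tv)h(v)\,dv.$$

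This proves the first assertion. The second follows from Minkowski's integral inequality, because $t\mapsto f^*(tv)$ has $L^p$ norm $v^{-1/p}\|f\|_p$. ∎

*Proof of Theorem 3.* Since $0\le T\le\kappa$, convexity gives

$$(T-\tau)_+\le \frac T\kappa\,(\kappa-\tau)_+ .$$

By (2), condition (9) therefore holds with $h=\kappa\mathbf 1_{(0,1/\kappa)}$. Lemma 7 gives the rearrangement inequality and the bound $\|M_{\mathcal B}\|_p\le\kappa^{1/p}p'$. In particular, $\limsup_{p\downarrow1}(p-1)\|M_{\mathcal B}\|_p\le\kappa$.

For the reverse inequality, let $f$ be the indicator of a unit cube and let $0<\kappa_0<\kappa$. By (8), there is $s_0>0$ such that $|\{M_{\mathcal B}f>s\}|\ge\kappa_0/s$ for $0<s<s_0$. Hence

$$\|M_{\mathcal B}\|_p^p\ge p\kappa_0\int_0^{s_0}s^{p-2}\,ds=\frac{p\kappa_0s_0^{p-1}}{p-1}.$$

Since $(p-1)^{1-1/p}\to1$ as $p\downarrow1$, this gives $\liminf_{p\downarrow1}(p-1)\|M_{\mathcal B}\|_p\ge\kappa_0$. Finally let $\kappa_0\uparrow\kappa$. ∎

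## 5. Euclidean balls: proof of Theorem 4

We may assume $n\ge2$. Write $B(x,r)$ for the open Euclidean ball, $\omega_n=|B(0,1)|$, and $\sigma$ for the uniform probability measure on the unit sphere. For $\rho>0$ put

$$\beta_n(\rho)=\frac{|B(e_1,1)\setminus B(0,\rho)|}{\omega_n}.$$

The volume of the intersection of two balls of given radii is a nonincreasing function of the distance between their centers. To see this, slice by lines parallel to the line of centers. It follows that

$$|B(y,r)\setminus B(x,\rho r)|\le\beta_n(\rho)\,|B(y,r)|\qquad\text{whenever }|x-y|\le r.\tag{12}$$

**Lemma 8.** *For every finite family of Euclidean balls and every $\rho>0$,*

$$\int(T-\rho^n)_+\le\beta_n(\rho)\,|U|.$$

*Proof.* Let $r_x$ be the radius of $B_x$. Split the integral (4) as $T=T_1+T_2$, where $T_1(z)$ is the contribution of those $x$ with $|x-z|<\rho r_x$.

Lemma 6 with $L=B(0,\rho\,\omega_n^{-1/n})$ gives $T_1\le|L|=\rho^n$. Hence $(T-\rho^n)_+\le T_2$. By Fubini's theorem and (12),

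$$\int T_2(z)\,dz=\int_U\frac{|B_x\setminus B(x,\rho r_x)|}{|B_x|}\,dx\le\beta_n(\rho)|U|.\qquad∎$$

### 5.1. Proof of part (a)

Put $a=1/p'$. Let $\mathrm B(\cdot,\cdot)$ be the Beta function. For fixed real $b,b'$, Stirling's formula and (1) give

$$2^n\,\mathrm B\Big(\frac n2+b,\ \frac{an}2+b'\Big)\asymp n^{-1/2}\gamma_p^{\,n}\qquad(n\to\infty),\tag{13}$$

with constants depending only on $p,b,b'$.

Under $\sigma$, the coordinate $\theta_1$ has density $d_n(1-t^2)^{(n-3)/2}$ on $(-1,1)$, where

$$d_n=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)}\asymp\sqrt n .$$

**Upper bound.** In polar coordinates, $B(e_1,1)=\{t\theta:0<t<2\theta_1\}$. So the function $W(\theta)=(2\theta_1)_+^n$ satisfies

$$\int W\,d\sigma=1,\qquad\beta_n(\rho)=\int(W-\rho^n)_+\,d\sigma .$$

Lemma 8 therefore says that (9) holds when $h$ is the decreasing rearrangement of $W$ with respect to $\sigma$. Use Lemma 7, Fubini's theorem and the substitution $\tau=(2c)^n$:

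$$
\begin{aligned}
\|M_n\|_p\le\int_0^1v^{-1/p}h(v)\,dv&=p'\int_0^\infty\sigma(W>\tau)^a\,d\tau\\
&=2^np'\,n\int_0^1c^{n-1}\sigma(\theta_1>c)^a\,dc.
\end{aligned}\tag{14}
$$

By the Cauchy–Schwarz inequality, $d_n/(n-1)=\int(\theta_1)_+\,d\sigma\le n^{-1/2}$. Hence, for $0<c<1$,

$$\sigma(\theta_1>c)\le\frac{d_n}c\int_c^1t(1-t^2)^{(n-3)/2}\,dt\le\frac{(1-c^2)^{(n-1)/2}}{c\sqrt n}.$$

Inserting this into (14) gives

$$
\begin{aligned}
\|M_n\|_p&\le2^np'\,n^{1-a/2}\int_0^1c^{n-1-a}(1-c^2)^{a(n-1)/2}\,dc\\
&=2^{n-1}p'\,n^{1-a/2}\,\mathrm B\Big(\frac{n-a}2,\ \frac{a(n-1)}2+1\Big).
\end{aligned}
$$

By (13), this is at most $c_p'\,n^{(1-a)/2}\gamma_p^{\,n}$. Since $1-a=1/p$, the upper bound follows.

**Lower bound.** This is due to [7], and we recall the argument. Let $f(x)=|x|^{-n/p}\mathbf 1_{\{1<|x|<R\}}$ and $0<\varepsilon<1$.

For $1/\varepsilon<|x|<R$, average $f$ over the ball with diameter $[0,x]$. This average is at most $M_nf(x)$, because every larger concentric ball contains $x$. After rotating and rescaling, we get

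$$M_nf(x)\ge|x|^{-n/p}\,\frac{2^n}{\omega_n}\int_{B(e_1/2,\,1/2)\setminus B(0,\varepsilon)}|y|^{-n/p}\,dy.$$

Take $L^p$ norms and divide by $\|f\|_p$. Letting $R\to\infty$ and then $\varepsilon\to0$ gives

$$\|M_n\|_p\ge2^np'\int(\theta_1)_+^{an}\,d\sigma=2^{n-1}p'\,d_n\,\mathrm B\Big(\frac{n-1}2,\ \frac{an+1}2\Big).$$

By (13), this is at least $c_p\gamma_p^{\,n}$. ∎

### 5.2. Proof of part (b)

Apply (7) to $f=\mathbf 1_A$ and $s=\alpha$. By Lemma 8, every admissible family satisfies

$$\alpha|U|\le\int_AT\le\rho^n|A|+\beta_n(\rho)|U|.$$

Together with (6), this gives

$$C_n(\alpha)\le\frac{\rho^n}{\alpha-\beta_n(\rho)}\qquad\text{if }\beta_n(\rho)<\alpha.\tag{15}$$

For a lower bound take $A=B(0,\rho)$. By (12), the average of $\mathbf 1_A$ on each ball $B(y,1)$ with $|y|\le1$ is at least $1-\beta_n(\rho)$. These balls cover $B(0,2)$, so

$$C_n(\alpha)\ge(2/\rho)^n\qquad\text{if }1-\beta_n(\rho)>\alpha.\tag{16}$$

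Fix $t\in\mathbb R$, and for large $n$ define $\rho_n>0$ by $\rho_n^2=2(1+t/\sqrt n)$. Then

$$\log\rho_n^n=\frac n2\log2+\frac t2\sqrt n+O(1).$$

Let $Z$ be uniformly distributed in $B(0,1)$. As $n\to\infty$, $\sqrt nZ_1$ converges in law to a standard normal variable. Also $\sqrt n(1-|Z|^2)\to0$ in probability, since $\mathbb E(1-|Z|^2)=2/(n+2)$. Therefore

$$\beta_n(\rho_n)=\mathbb P\big(1+2Z_1+|Z|^2\ge\rho_n^2\big)\longrightarrow\Phi(-t).$$

Put $q=\Phi^{-1}(\alpha)$ and $X_n=n^{-1/2}\big(\log C_n(\alpha)-\frac n2\log2\big)$. For every $t>-q$, (15) gives $\limsup X_n\le t/2$. For every $t>q$, (16) gives $\liminf X_n\ge-t/2$. Hence $X_n\to-q/2$. ∎

## 6. Constant curvature: proof of Theorem 5

In this section $|\cdot|$ denotes Riemannian volume.

On $\mathbb S^n$, suppose first that $|f|$ has average greater than $s$ on some ball $B$ of radius greater than $\pi/2$. Then $s|\mathbb S^n|\le2s|B|\le2\|f\|_1$, and the required upper bound holds at level $s$. So on the sphere we need only consider radii at most $R=\pi/2$.

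In both spaces, an open ball of radius at most $R$ contains the minimizing geodesic between any two of its points. Given a finite family of such balls, define $U$, $B_x$ and $T$ as in Section 2. Formulas (2)–(4), (6) and (7) remain valid.

Fix $z$, and write $x(u,\theta)=\exp_z(u\theta)$, with $0<u<\pi$ on the sphere. The volume element in these coordinates is $V'(u)\,du\,d\sigma(\theta)$. Let $I_\theta$ be the set of $u$ for which $x(u,\theta)\in U$ and $z\in B_{x(u,\theta)}$.

Take $t\in I_\theta$, and let $r$ be the radius of $B_{x(t,\theta)}$. This ball contains $x(u,\theta)$ for all $0<u\le t$, and $t<2r$. By (3),

$$\int_{I_\theta\cap(0,t]}\frac{V'(u)\,du}{|B_{x(u,\theta)}|}\le\frac{V(t)}{V(r)}\le\Lambda:=\sup_{0<r\le R}\frac{V(2r)}{V(r)}.$$

Letting $t\to\sup I_\theta$ and integrating in $\theta$ gives $T\le\Lambda$. By (6) and (7), the weak type constant for radii at most $R$ is at most $\Lambda$.

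Conversely, fix a point $o$ and $0<r\le R$. Every point at distance less than $2r$ from $o$ lies, together with $o$, in an open ball of radius $r$. Testing on approximate point masses at $o$, as in Section 3, shows that the constant is at least $V(2r)/V(r)$. So it equals $\Lambda$.

It remains to compute $\Lambda$. The density $V'(u)$ is proportional to $\sin^{n-1}u$ on $\mathbb S^n$ and to $\sinh^{n-1}u$ on $\mathbb H^n$. Since $V(2r)=\int_0^r2V'(2u)\,du$, the ratio $V(2r)/V(r)$ is the mean over $[0,r]$, with weight $V'$, of $2^n\cos^{n-1}u$ or $2^n\cosh^{n-1}u$ respectively.

On $\mathbb S^n$ this mean is at most $2^n$ and tends to $2^n$ as $r\to0$, so $\Lambda=2^n$. On $\mathbb H^n$ it increases with $r$, so $\Lambda=V(2R)/V(R)$. ∎
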